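\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ce}{\mathrm{e}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\renewcommand{\epsilon}{\varepsilon}

\title{Random surfaces without uniform convexity:\\ log-Sobolev inequality and relaxation time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider random surfaces on a graph $G$ in which neighboring heights interact through an even convex potential $U$. When $U$ is uniformly convex, the Bakry--\'Emery criterion gives a log-Sobolev inequality in the metric of the Gaussian free field, with a constant independent of $G$. We remove the assumption of uniform convexity on all graphs with bounded degrees. The log-Sobolev constant of the surface is at most a constant multiple of that of a single edge, so the inequality holds exactly when $U$ grows at least quadratically. This covers $U(x)=x^4$ and uniformly random Lipschitz functions. It follows that these measures satisfy the Kannan--Lov\'asz--Simonovits conjecture in the stronger log-Sobolev form, and that their Langevin dynamics lose entropy at the optimal rate.
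\newline\newline
\emph{Keywords and phrases.} random surface, log-Sobolev inequality, Lipschitz function, log-concave measure.
\end{abstract}

\section{Introduction}

The simplest random surface lives on a tree. Pin the root at height zero and give the edges independent increments with density proportional to $\ce^{-U}$. A log-Sobolev inequality for one increment then holds, with the same constant, for the whole surface. Once the graph has cycles, the increments are dependent.

Let $G=(V,E)$ be a connected graph with $n$ vertices and maximum degree at most $\Delta\geq2$, and let $\emptyset\neq V_0\subsetneq V$. A \emph{potential} is an even convex function $U\colon\R\to[0,\infty]$ that vanishes at $0$, is finite near $0$, and is not identically zero. The surface is the probability measure
\[
 \mu(d\phi)=Z^{-1}\ce^{-H(\phi)}\,d\phi,\qquad H(\phi)=\sum_{uv\in E}U(\phi_u-\phi_v),
\]
on functions $\phi\colon V\to\R$ that vanish on $V_0$. For $U(x)=x^2/2$ it is the Gaussian free field. Its covariance is then $L^{-1}$, where $L$ is the Laplacian of $G$ with zero boundary values on $V_0$. Write $\partial f$ for the vector of partial derivatives of $f$, and $\Ent(f)=\E[f\log f]-\E f\log\E f$. Let $\Lambda(G,U)$ be the smallest $\Lambda$ such that
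\begin{equation}\label{eq:lsi}
 \Ent_\mu(f^2)\leq\Lambda\,\E_\mu\big[(\partial f)^{T}L^{-1}\,\partial f\big]
\end{equation}
for all bounded smooth $f$ with bounded gradient. The criterion of Bakry and \'Emery~\cite{BE85} gives $\Lambda(G,U)\leq 2/\inf U''$ on every graph. This bound implies variance estimates of Brascamp--Lieb type~\cite{BL76}, Gaussian concentration for nonlinear observables, and fast relaxation of the dynamics.

For many natural potentials, $\inf U''=0$. Two examples are $U(x)=x^4$ and the \emph{hammock} potential, which is $0$ on $[-1,1]$ and infinite elsewhere, so that $\mu$ is uniform on Lipschitz functions. The question of what survives without uniform convexity goes back to Brascamp, Lieb and Lebowitz~\cite{BLL75}, and most progress concerns linear observables. Magazinov and Peled~\cite{MP22} bounded the variance of a height on tori when $U''>0$ almost everywhere, and Dario~\cite{Dar24} treated degenerate potentials of superquadratic growth. Sellke~\cite{Sel24} proved localization on transient graphs under a monotonicity condition that excludes both examples above. Under a condition of the same kind, Buchholz, Cotar and Schweiger~\cite{BCS26} obtained a Brascamp--Lieb inequality for odd observables. For the hammock on the triangular lattice, a recent preprint~\cite{OAI26} establishes the Gaussian scaling limit. On cycles, \eqref{eq:lsi} is known for bounded perturbations of uniformly convex potentials~\cite{MO13}. To our knowledge, neither \eqref{eq:lsi} nor its Poincar\'e form has been established with a volume-independent constant for our two examples in any dimension $d\geq2$.

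One local step of our proof uses an idea from load balancing. Bringmann, Sauerwald, Stauffer and Sun~\cite{BSSS16} analyze an allocation process whose load vector is always Lipschitz. They shift the loads by a multiple of the distance from a vertex and call the results \emph{weights}. A question about that vertex then becomes a question about the extreme weights, which they answer by comparison with an independent model. We use similar weights for surfaces. The largest weight on a sphere determines whether the surface can be flattened at the center, and a density bound shows that it usually can.

\subsection{Results}

\subsubsection*{Log-Sobolev inequality}
Let $\Lambda(U)$ be the value of $\Lambda(G,U)$ for a single edge with one end pinned. This is the log-Sobolev constant of one increment. Our main result says that cycles in the graph cost at most a constant factor.

\begin{thm}[Log-Sobolev inequality]\label{thm:main}
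There is a constant $C(\Delta)$ such that, for all $G$, $V_0$ and $U$ as above,
\[
 \Lambda(G,U)\leq C(\Delta)\,\Lambda(U).
\]
Moreover, $\Lambda(U)<\infty$ if and only if $\liminf_{x\to\infty}U(x)/x^2>0$.
\end{thm}

We deduce this from the explicit bound in Theorem~\ref{thm:explicit}, proved in Section~\ref{sec:lsi}.

\subsubsection*{Isotropic position}
Let $\Sigma$ be the covariance matrix of $\mu$. The conjecture of Kannan, Lov\'asz and Simonovits~\cite{KLS95} asserts that $\Var f\leq C\,\E[(\partial f)^T\Sigma\,\partial f]$ for all log-concave measures. Our surfaces satisfy the same inequality with entropy in place of variance.

\begin{thm}[Isotropic log-Sobolev inequality]\label{thm:kls}
If $\Lambda(U)<\infty$, then there is $C=C(U,\Delta)$ such that
\[
 \Ent_\mu(f^2)\leq C\,\E_\mu\big[(\partial f)^T\Sigma\,\partial f\big]
\]
for all bounded smooth $f$ with bounded gradient.
\end{thm}

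The entropy inequality is false for general log-concave measures, such as the exponential distribution. It therefore does not follow from general bounds of Kannan--Lov\'asz--Simonovits type such as~\cite{Kla23}, even with a dimension-free constant.

\subsubsection*{Relaxation time}
The \emph{Langevin dynamics} is the diffusion with Dirichlet form $\E_\mu\|\partial f\|_2^2$. For smooth $U$ it solves $d\phi=-\partial H\,dt+\sqrt2\,dB$. For the hammock it is reflected Brownian motion, and each reflection moves mass down a saturated edge, much as in the process of~\cite{BSSS16}. Let $\lambda$ be the smallest eigenvalue of $L$, and let $\KL$ denote relative entropy.

\begin{thm}[Relaxation]\label{thm:dyn}
If $\Lambda(U)<\infty$, then there are $c,C>0$, depending only on $U$ and $\Delta$, for which the following hold.
\begin{enumerate}
\item The law $\nu_t$ of the dynamics satisfies $\KL(\nu_t|\mu)\leq \ce^{-c\lambda t}\KL(\nu_0|\mu)$. The spectral gap lies between $c\lambda$ and $C\lambda$.
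\item Let $\epsilon\in(0,1)$. From any $\phi_0$ in the support of $\mu$, the dynamics is within $\epsilon$ of $\mu$ in total variation after time $C\lambda^{-1}\log\big(n(1+\|\phi_0\|_\infty)/\epsilon\big)$.
\end{enumerate}
\end{thm}

Theorems~\ref{thm:kls} and~\ref{thm:dyn} are proved in Section~\ref{sec:cons}.

\section{Background and notation}\label{sec:prelim}

Edges inside $V_0$ play no role, so we delete them. Every component of $G$ still meets $V_0$. We write $d(u,w)$ for the graph distance and $B_u^r$ for the ball of radius $r$ around $u$. Orient the edges arbitrarily and let $\nabla_e\phi$ be the increment of $\phi$ along $e$.

The space $\cX$ of functions vanishing on $V_0$ is given the inner product $\langle\phi,\psi\rangle=\sum_e\nabla_e\phi\,\nabla_e\psi$, with norm $|\cdot|$. The gradient of $f$ in this metric is $Df=L^{-1}\partial f$, and the right side of~\eqref{eq:lsi} is $\Lambda\,\E_\mu|Df|^2$. Put $D_ef=\nabla_e(Df)$. By the definition of the inner product, and because $\partial_wf=\langle Df,\mathbf 1_w\rangle$,
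\begin{equation}\label{eq:frame}
 \sum_e(D_ef)^2=|Df|^2,\quad \sum_e|DD_ef|^2=\|D^2f\|_{\rm HS}^2,\quad
 |\partial_wf|\leq\min\Big\{\sqrt\Delta\,|Df|,\sum_{e\ni w}|D_ef|\Big\}.
\end{equation}

Call a potential \emph{normalized} if it is finite and smooth and $U(1)=1$. Convexity then gives
\begin{equation}\label{eq:norm}
 U\leq1\text{ on }[-1,1],\qquad U'(1)\geq1,\qquad U(x)\geq|x|\text{ for }|x|\geq1 .
\end{equation}
The next lemma lets us work with normalized potentials, as long as our constants are uniform over them.

\begin{lem}[Approximation]\label{lem:approx}
Suppose that $x^2\leq1+U(x)$ for all $x$. Then there are smooth finite potentials $U_j$ with $x^2\leq4(1+U_j(x))$ whose surface measures converge to $\mu$ in total variation and in second moments. The numbers $s_j>0$ defined by $U_j(s_j)=1$ are bounded away from zero.
\end{lem}
\begin{proof}
For $j\geq2$ let $V_j(x)=\inf_y\{U(y)+j(x-y)^2\}$. This is a finite potential with $x^2\leq2(1+V_j(x))$, and $V_j$ increases to $U$ at all but at most two points. Convolve $V_j$ with a narrow even mollifier and subtract the value at $0$, obtaining $U_j$. We can arrange that $|U_j-V_j|\leq1/j$ on $[-j,j]$ and, by Jensen's inequality, that $U_j\geq V_j-1/2$ everywhere. This gives the quadratic bound, and dominated convergence gives the convergence of the measures. If $s>0$ satisfies $U(s)\leq1/2$, then $U_j(s)\leq1$, so $s_j\geq s$.
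\end{proof}

Until the end of the proof of Proposition~\ref{pro:ball}, $U$ is normalized. The constants $c,C,C_0,C_1,\dots$ depend only on $\Delta$. To work on a compact set, we let $\mu_\rho$ be $\mu$ conditioned on the ball $\Omega_\rho=\{|\phi|\leq\rho\}$, where $\rho$ is always large enough that $\mu(\Omega_\rho)\geq1/2$. The symbols $\E$ and $\Ent$ without a subscript refer to $\mu_\rho$.

For each edge $e$ fix an endpoint $u(e)\notin V_0$. A set of edges is \emph{scattered} if these endpoints are distinct and pairwise non-adjacent. Let $m=\Delta(\Delta+1)$. By greedy selection, every set $S$ of edges splits into $m$ scattered sets. Likewise, $S$ has a scattered subset of size at least $|S|/m$ containing any prescribed edge of $S$.

The following lemma compares the surface with independent increments. For Lipschitz potentials, a bound on the probability that given edges are all nearly saturated was proved with cluster algorithms by Cohen-Alloro and Peled~\cite{CP20}.

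\begin{lem}[Comparison with independent increments]\label{lem:indep}
Let $\{e_1,\dots,e_k\}$ be scattered, with $k\geq1$. Under $\mu$ and under $\mu_\rho$, the vector $(\nabla_{e_i}\phi)_{i\leq k}$ has density at most $\prod_iC_0\ce^{-U(t_i)}$ at $(t_1,\dots,t_k)$, where $C_0=2(4\ce)^\Delta$.
\end{lem}
\begin{proof}
It suffices to treat $\mu$, with $(4\ce)^\Delta$ in place of $C_0$. Let $E'$ be the set of edges incident to the vertices $u(e_i)$. Put $H'=\sum_{e\notin E'}U(\nabla_e\phi)$, which does not depend on the heights of those vertices. Choose intervals $J_e$ for $e\in E'$, of length $\epsilon\leq1$ if $e$ is one of the $e_i$ and of length $1$ otherwise. Define
\[
 \cA=\{\nabla_e\phi\in J_e\text{ for all }e\in E'\},\qquad \cA'=\{|\nabla_e\phi|\leq|J_e|/2\text{ for all }e\in E'\}.
\]
The measure $\ce^{-H'}d\phi$ is even and log-concave, and $\cA'\supseteq\frac12\cA+\frac12(-\cA)$. So the Pr\'ekopa--Leindler inequality gives $\int_\cA \ce^{-H'}\leq\int_{\cA'}\ce^{-H'}$.

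Fix all heights other than those of the $u(e_i)$. The resulting section of $\cA'$ has volume at most $\epsilon^k$. If it contains a point, then on the unit cube centered at that point all increments along $E'$ lie in $[-1,1]$, so $H\leq H'+\Delta k$ there. Hence $\int_{\cA'}\ce^{-H'}\leq\epsilon^k\ce^{\Delta k}Z$, and
\[
 \mu(\cA)\leq\epsilon^k\ce^{\Delta k}\prod_{e\in E'}\exp\Big(-\inf_{J_e}U\Big).
\]
For each $e\in E'$ other than the $e_i$, sum over $J_e=[j,j+1]$ with $j\in\mathbb Z$. By~\eqref{eq:norm}, each such sum contributes a factor of at most $4$. Now let $\epsilon\to0$.
\end{proof}

\section{Key technical argument}\label{sec:key}

By~\eqref{eq:norm} we have $\int_0^1U''\geq1$. So every edge has some curvature available, although it may be concentrated very close to $\pm1$, as it is for approximations of the hammock. In this section we show that a bounded piece of the surface can usually be rearranged so as to reach that curvature.

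Let $R\geq16$ be an integer, to be fixed in Lemma~\ref{lem:rare}. Define $\ell>0$ by $U(\ell)=R^2$, so that $1\leq\ell\leq R^2$. For $u\notin V_0$, the \emph{weight} of a vertex $w$ seen from $u$ is
\[
 W_w=|\phi_w-\phi_u|-\ell\,d(u,w).
\]
We say that $u$ is \emph{calm} if
\begin{enumerate}
\item[(i)] $|\nabla_e\phi|\leq\ell$ for every edge with both ends in $B_u^R$, and
\item[(ii)] $W_w\leq-4\ell$ for every $w$ with $d(u,w)=R$.
\end{enumerate}
Let $Q_u=B_u^{R-1}\setminus V_0$, and let $E_u$ be the set of edges with an endpoint in $Q_u$. The first lemma flattens the surface around a calm vertex.

\begin{lem}\label{lem:flat}
Suppose that $u$ is calm for $\phi$, and let $v$ be a neighbor of $u$. There is $\psi\in\cX$, equal to $\phi$ outside $Q_u$, such that $|\nabla_e\psi|\leq\ell$ for all $e\in E_u$ and
\begin{equation}\label{eq:half}
 \psi_w-\psi_v=1/2\quad\text{for every $w\in B_u^1\setminus\{v\}$ with $\{v,w\}\not\subseteq V_0$.}
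\end{equation}
\end{lem}
\begin{proof}
Put $a=\operatorname{sgn}(\phi_u)(|\phi_u|-2\ell)_+$ and $\sigma(w)=\ell\,(d(u,w)-2)_+$. On $B_u^R$, replace $\phi_w$ by the median of $a-\sigma(w)$, $\phi_w$ and $a+\sigma(w)$. Each of these three functions changes by at most $\ell$ along an edge of the ball, and hence so does their median.

If $d(u,w)=R$, then (ii) gives $|\phi_w-a|\leq\ell(R-2)=\sigma(w)$, so $\phi_w$ is unchanged. If $w\in V_0\cap B_u^R$, then (i) gives $|\phi_u|\leq\ell\,d(u,w)$. Hence $|a|\leq\sigma(w)$, and again $\phi_w=0$ is unchanged. The new function therefore agrees with $\phi$ outside $Q_u$, and it equals $a$ on $B_u^2$.

Finally, if $v\notin V_0$, lower $v$ by $1/2$. If $v\in V_0$, raise every vertex of $B_u^1\setminus V_0$ by $1/2$. This last change affects only edges inside $B_u^2$.
\end{proof}

Next we show that it costs entropy to prevent vertices from being calm. Throughout, $\delta=\ce^{-130}/4$.

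\begin{lem}\label{lem:rare}
There is $R=R(\Delta)$ such that, for every probability measure $\nu$ on $\Omega_\rho$, the number of vertices $u\notin V_0$ with $\nu(u\text{ is not calm})>\delta$ is at most $C_1\KL(\nu|\mu_\rho)$.
\end{lem}
\begin{proof}
Since $U'(\ell)\geq1$, we have $\int_\ell^\infty \ce^{-U}\leq \ce^{-R^2}$. Since $U(x)\geq x-1$ and $R\geq16$,
\[
 \int_{|x|\geq\ell(1-8/R)}\ce^{-U(x)}dx\leq2\Big(\frac{8\ell}{R}\,\ce^{1-\ell/2}+\ce^{-R^2}\Big)\leq\frac{34}R .
\]
Suppose that $u$ is not calm. If (i) fails, one of at most $\Delta^{R+2}$ edges has $|\nabla_e\phi|>\ell$. Otherwise, some geodesic of length $R$ from $u$ has $\sum_e(\ell-|\nabla_e\phi|)<4\ell$, and all terms of this sum are nonnegative. At least $R/2$ of its edges then satisfy $|\nabla_e\phi|\geq\ell(1-8/R)$, and these contain a scattered set of size at least $R/(2m)$. There are at most $(2\Delta)^R$ possibilities for this set.

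Let $u_1,\dots,u_k$ have mutual distances at least $2R+2$. The union of the edge sets just found for the different $u_i$ is scattered. For $R\geq34C_0$, Lemma~\ref{lem:indep} and a union bound give
\[
 \mu_\rho(\text{no $u_i$ is calm})\leq p^k,\qquad p=2C_0\Delta^{R+2}\ce^{-R^2}+(2\Delta)^R\Big(\frac{34C_0}R\Big)^{R/(2m)}.
\]
As $R\to\infty$ we have $p\to0$. Fix $R$ with $p\leq\delta/4$.

Now take $u_1,\dots,u_k$ to be a maximal family with these mutual distances among the vertices counted in the lemma. Let $N$ be the number of them that are not calm. Expanding $\ce^N$ over subsets gives $\E\,\ce^N\leq(1+2p)^k$. By Lemma~\ref{lem:entropy},
\[
 k\delta\leq\E_\nu N\leq\KL(\nu|\mu_\rho)+k\delta/2 .
\]
So $k\leq2\KL(\nu|\mu_\rho)/\delta$. By maximality, the number to be bounded is at most $\Delta^{2R+2}k$.
\end{proof}

We now turn the flattening into an inequality, which will take the place of a lower bound on $U''$. Let $\mathcal G_u$ be the event that $u$ is calm and $|\phi|\leq\rho/2$.

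\begin{pro}\label{pro:local}
Let $\rho$ be large enough in terms of $\Delta$. For every edge $e$, with $u=u(e)$, and every Lipschitz function $h\geq0$ on $\Omega_\rho$,
\[
 \E\big[h\,\mathbf 1_{\mathcal G_u}\big]\leq C_2\,\E\Big[U''(\nabla_e\phi)\,h+\sum_{w\in Q_u}|\partial_wh|\Big].
\]
\end{pro}
\begin{proof}
Write $e=uv$ and $Q=Q_u$. Fix heights outside $Q$ that admit a completion $\phi\in\mathcal G_u$. Let $\pi$ be the conditional law of the heights in $Q$. Its density is proportional to $\ce^{-H_Q}$ on a convex section of $\Omega_\rho$, where $H_Q(\chi)=\sum_{e'\in E_u}U(\nabla_{e'}\chi)$. It suffices to bound $\E_\pi h$ by the right side of the claim with $\E_\pi$ in place of $\E$.

Take $\psi$ from Lemma~\ref{lem:flat}. Then $H_Q(\psi)\leq C$ and $|\psi-\phi|\leq C$. For large $\rho$, the section therefore contains every $\chi$ with $\|\chi-\psi\|_\infty\leq1$.

We first bound the spread of $\pi$. The map $\chi\mapsto(\psi+\chi)/2$ sends the section into itself. By convexity of $H_Q$,
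\[
 \int\ce^{-H_Q}\geq2^{-|Q|}\ce^{-H_Q(\psi)/2}\int\ce^{-H_Q/2},
\]
that is, $\E_\pi\ce^{H_Q/2}\leq C$. Each vertex of $Q$ is joined to $V\setminus Q$ by a path in $E_u$, and $|x|\leq U(x)+1$. So $\|\chi-\psi\|_\infty\leq H_Q(\chi)+C$. It follows that $\E_\pi\|\chi-\psi\|_2^2\leq M^2$ for some $M=M(\Delta)\geq1$. Lemma~\ref{lem:cheeger} now gives
\begin{equation}\label{eq:l1}
 \E_\pi|h-\E_\pi h|\leq C\sum_{w\in Q}\E_\pi|\partial_wh|.
\end{equation}

Next consider the set
\[
 \cA=\big\{\chi:\ 0\leq\chi_u-\chi_v\leq1,\ \ |\chi_w-\psi_w|\leq1/4\text{ for all }w\in Q\setminus\{u\}\big\}.
\]
By~\eqref{eq:half}, it lies in the section and contains $\{\|\chi-\psi\|_\infty\leq1/4\}$. Let $s=1/(8M)$. The map $\chi\mapsto\psi+s(\chi-\psi)$ sends the part of the section where $\|\chi-\psi\|_2\leq2M$ into $\cA$, and that part has $\pi$-measure at least $3/4$. The map increases $H_Q$ by at most $H_Q(\psi)$. Hence
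\begin{equation}\label{eq:piA}
 \pi(\cA)\geq\tfrac34\,s^{|Q|}\ce^{-H_Q(\psi)}\geq c .
\end{equation}

The set $\cA$ is a union of unit segments along which only $\chi_u$ varies. On $\cA$ we have $\chi_w-\chi_v\in[0,1]$ for all $w\in B_u^1$, again by~\eqref{eq:half}. All increments at $u$ thus lie in $[-1,1]$, and the density of $\pi$ varies by a factor of at most $\ce^\Delta$ along each segment. On a segment, $\int U''(\nabla_e\chi)=U'(1)\geq1$, so
\[
 \int h\leq\min h+\int|\partial_uh|\leq\int U''(\nabla_e\chi)\,h+\int|\partial_uh| .
\]
Therefore $\E_\pi[h\mathbf 1_\cA]\leq\ce^\Delta\,\E_\pi[U''(\nabla_e\chi)h+|\partial_uh|]$. Since
$\pi(\cA)\E_\pi h\leq\E_\pi[h\mathbf 1_\cA]+\E_\pi|h-\E_\pi h|$,
the claim follows from~\eqref{eq:l1} and~\eqref{eq:piA}.
\end{proof}

\section{Log-Sobolev inequality}\label{sec:lsi}

We prove the following explicit form of Theorem~\ref{thm:main}.

\begin{thm}[Explicit version of Theorem~\ref{thm:main}]\label{thm:explicit}
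If a potential satisfies $x^2\leq\Gamma(1+U(x))$ for all $x$, then $\Lambda(G,U)\leq C(\Delta)\,\Gamma$.
\end{thm}

Proposition~\ref{pro:local} gives no information when $u$ is not calm, and a general test function could put its derivatives on exactly those configurations. We avoid this by working with a single, extremal test function. Its own measure satisfies a log-Sobolev inequality, which keeps its derivatives from concentrating on rare events.

The use of extremals together with Bochner's formula is due to Rothaus~\cite{Rot81,Rot86}. Recovering curvature from a part of the space on which one derivative must be small follows Klartag~\cite{Kla09}. The transport inequality in Step~3 is the one behind the HWI inequality~\cite{OV00,Cor02}.

\begin{pro}\label{pro:ball}
Let $U$ be normalized, with $x^2\leq\Gamma(1+U(x))$. For all sufficiently large $\rho$, every smooth $f$ satisfies $\Ent(f^2)\leq C\Gamma\,\E|Df|^2$.
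\end{pro}
\begin{proof}
Take $\rho$ so large that Proposition~\ref{pro:local} applies and
\begin{equation}\label{eq:rho}
 \delta\log\big(1/\mu_\rho(|\phi|>\rho/2)\big)\geq|E|+1 .
\end{equation}
Let $\Lambda$ be the optimal log-Sobolev constant of $\mu_\rho$, and put $\beta=2/\Lambda$. Since $\Gamma\geq1/2$, it is enough to show that $\beta\geq c/\Gamma$.

\medskip\noindent\emph{Step 1: the extremal.}
By Lemma~\ref{lem:min}, the functional $\E|Dg|^2-\beta\Ent(g^2)$ attains a minimum $\kappa<0$ subject to $\E g^2=1$. The minimizer $g$ is smooth and positive on $\Omega_\rho$ and has zero normal derivative. With $\cL$ the generator of the form $\E|Df|^2$, it satisfies
\begin{equation}\label{eq:el}
 -\cL g=g\,(\beta\log g^2+\kappa).
\end{equation}
Define
\[
 \nu=g^2\mu_\rho,\quad K=\KL(\nu|\mu_\rho),\quad F_e=D_eg/g,\quad I_e=\E_\nu F_e^2,\quad I=\sum_eI_e .
\]
Then $\kappa=I-\beta K<0$. In particular $g$ is not constant, and
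\begin{equation}\label{eq:IK}
 0<I<\beta K .
\end{equation}

For smooth $\zeta$ we have $|D(g\zeta)|^2=g^2|D\zeta|^2+\langle Dg,D(g\zeta^2)\rangle$. Integrating by parts and using~\eqref{eq:el},
\begin{equation}\label{eq:ground}
 \E|D(g\zeta)|^2=\E_\nu|D\zeta|^2+\E_\nu\big[\zeta^2(\beta\log g^2+\kappa)\big].
\end{equation}
Minimality gives $\E|D(g\zeta)|^2-\beta\Ent(g^2\zeta^2)\geq\kappa\,\E_\nu\zeta^2$. Also, $\Ent(g^2\zeta^2)=\Ent_\nu(\zeta^2)+\E_\nu[\zeta^2\log g^2]$. Substituting~\eqref{eq:ground}, we obtain a log-Sobolev inequality for $\nu$:
\begin{equation}\label{eq:lsinu}
 \beta\Ent_\nu(\zeta^2)\leq\E_\nu|D\zeta|^2 .
\end{equation}

Next, Lemma~\ref{lem:reilly} and~\eqref{eq:frame} give
\[
 \sum_e\E\big[|DD_eg|^2+U''(\nabla_e\phi)(D_eg)^2\big]\leq\E(\cL g)^2=\E\big[(\beta\log g^2+\kappa+2\beta)|Dg|^2\big].
\]
The last equality comes from integrating by parts and differentiating~\eqref{eq:el}. Apply~\eqref{eq:ground} with $\zeta=F_e$ to each term $\E|DD_eg|^2$. The terms involving $\beta\log g^2+\kappa$ cancel, leaving
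\begin{equation}\label{eq:bochner}
 \sum_eJ_e\leq2\beta I,\qquad\text{where } J_e=\E_\nu\big[|DF_e|^2+U''(\nabla_e\phi)F_e^2\big].
\end{equation}

\medskip\noindent\emph{Step 2: exceptional edges.}
Let $S$ be the set of edges $e$ for which either $\nu(\mathcal G_{u(e)})<1-2\delta$, or $I_{e'}>\beta$ for some $e'\in E_{u(e)}$. We claim that
\begin{equation}\label{eq:S}
 |S|\leq CK .
\end{equation}
If $\nu(|\phi|>\rho/2)>\delta$, then Lemma~\ref{lem:entropy} and~\eqref{eq:rho} give $K\geq|E|$, and the claim holds. Otherwise, the first condition forces $\nu(u(e)\text{ is not calm})>\delta$. By Lemma~\ref{lem:rare}, this happens for at most $\Delta C_1K$ edges. By~\eqref{eq:IK}, at most $K$ edges $e'$ have $I_{e'}>\beta$, and each lies in $E_{u(e)}$ for at most $C$ edges $e$. This proves~\eqref{eq:S}.

We also need a bound on the increments along $S$. We have $\int\ce^{-U/2}\leq7$. For scattered $S'\subseteq S$, Lemmas~\ref{lem:indep} and~\ref{lem:entropy} therefore give
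\[
 \tfrac12\sum_{e\in S'}\E_\nu U(\nabla_e\phi)\leq K+|S'|\log(7C_0).
\]
The same bound holds with $\mu_\rho$ in place of $\nu$. Split $S$ into $m$ scattered sets, and use~\eqref{eq:S} and $x^2\leq\Gamma(1+U(x))$. This yields
\begin{equation}\label{eq:incr}
 2\sum_{e\in S}\Big(\E_\nu(\nabla_e\phi)^2+\E(\nabla_e\phi)^2\Big)\leq C_3\Gamma K .
\end{equation}

\medskip\noindent\emph{Step 3: the other edges carry a fixed fraction of $I$.}
Let $T$ be the optimal transport map from $\nu$ to $\mu_\rho$, and let $\nu_s$ be the image of $\nu$ under $\phi\mapsto\phi+s(T\phi-\phi)$. By Lemmas~\ref{lem:transport} and~\ref{lem:entropy},
\[
 (1-s)K\geq\KL(\nu_s|\mu_\rho)\geq\E_{\nu_s}\log g^2\qquad(0\leq s\leq1),
\]
with equality throughout at $s=0$. Differentiating the outer terms at $s=0$ gives
\[
 K\leq2\sum_e\E_\nu\big[F_e\,\nabla_e(\phi-T\phi)\big].
\]
Put $\tau_e=\E_\nu(\nabla_e(\phi-T\phi))^2$. Then $\sum_e\tau_e\leq\Lambda K$ by Lemma~\ref{lem:transport}, and $\sum_{e\in S}\tau_e\leq C_3\Gamma K$ by~\eqref{eq:incr}. Write $I'=\sum_{e\notin S}I_e$. The Cauchy--Schwarz inequality and~\eqref{eq:IK} give
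\[
 K\leq2K\sqrt{C_3\Gamma\beta}+2\sqrt{I'\Lambda K}.
\]
If $\beta\geq1/(16C_3\Gamma)$, we are done. Otherwise the first term is at most $K/2$, and so
\[
 I'\geq\frac K{16\Lambda}=\frac{\beta K}{32}\geq\frac I{32}.
\]
Comparing with~\eqref{eq:bochner}, we find an edge $e\notin S$ with $I_e>0$ and $J_e\leq64\beta I_e$.

\medskip\noindent\emph{Step 4: one edge.}
Fix this edge, and let $u=u(e)$ and $\zeta=F_e/\sqrt{I_e}$. Then
\begin{equation}\label{eq:zeta}
 \E_\nu\zeta^2=1,\qquad \E_\nu\big[|D\zeta|^2+U''(\nabla_e\phi)\zeta^2\big]\leq64\beta .
\end{equation}
By~\eqref{eq:lsinu}, the probability measure $\zeta^2\nu$ has relative entropy at most $64$ with respect to $\nu$. It gives mass at least $1/2$ to the event $\{\zeta^2\geq1/2\}$. Lemma~\ref{lem:entropy} thus implies $\nu(\zeta^2\geq1/2)\geq\ce^{-130}=4\delta$.

Set $h=g^2\min\{\zeta^2,1\}$. Since $e\notin S$, we have $\nu(\mathcal G_u)\geq1-2\delta$, and hence $\E[h\mathbf 1_{\mathcal G_u}]\geq\delta$. On the other hand, \eqref{eq:zeta} gives $\E[U''(\nabla_e\phi)h]\leq64\beta$. For $w\in Q_u$, we use~\eqref{eq:frame}, \eqref{eq:zeta} and the fact that $I_{e'}\leq\beta$ on $E_u$ to get
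\[
 \E|\partial_wh|\leq2\sqrt\Delta\,\E_\nu|D\zeta|+2\sum_{e'\ni w}\E_\nu|F_{e'}|\leq\big(16\sqrt\Delta+2\Delta\big)\sqrt\beta .
\]
Proposition~\ref{pro:local} now yields $\delta\leq C(\beta+\sqrt\beta)$. Therefore $\beta\geq c$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:explicit}]
For normalized $U$, let $\rho\to\infty$ in Proposition~\ref{pro:ball}. Replacing $U(x)$ by $U(sx)$ divides both $\Lambda(G,U)$ and $\Gamma$ by $s^2$. So the theorem holds for all smooth finite potentials. In general, rescale so that $\Gamma=1$ and pass to the limit in~\eqref{eq:lsi} using Lemma~\ref{lem:approx}.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}]
Suppose that $\Lambda=\Lambda(U)$ is finite. Let $X$ have density $\ce^{-U}/z$. By Lemma~\ref{lem:herbst}, $\Var X\leq\Lambda/2$ and $\Pr[|X|\geq t]\leq2\ce^{-t^2/\Lambda}$. A density bounded by $1/z$ has variance at least $z^2/12$, so $z^2\leq6\Lambda$. For $x\geq\sqrt{6\Lambda}$ we obtain
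\[
 \ce^{-U(x)}\leq\frac xz\,\ce^{-U(x)}\leq\Pr[|X|\geq x/2]\leq2\ce^{-x^2/(4\Lambda)} .
\]
Thus $x^2\leq6\Lambda(1+U(x))$ for all $x$. This gives the growth condition, and Theorem~\ref{thm:explicit} gives the stated bound. Conversely, the growth condition provides a finite $\Gamma$, and Theorem~\ref{thm:explicit} applied to one edge shows that $\Lambda(U)<\infty$.
\end{proof}

\section{Isotropic position and relaxation time}\label{sec:cons}

Both remaining theorems need to know that $L^{-1}$ is not too large. We prove this by a Mermin--Wagner argument in which the shift is kept constant across steep edges. That device is due to Richthammer~\cite{Ric07}, and Mi{\l}o\'s and Peled~\cite{MP15} applied it to surfaces.

\begin{pro}\label{pro:lower}
If $\Lambda(U)<\infty$, then $\Sigma\succeq c(U,\Delta)\,L^{-1}$.
\end{pro}
\begin{proof}
By scaling and Lemma~\ref{lem:approx}, it suffices to treat normalized $U$ with a constant depending only on $\Delta$. In this proof $\E$ refers to $\mu$. Fix $\eta\in\cX$ and let $f(\phi)=\langle\eta,\phi\rangle$. We must show that $\Var f\geq c|\eta|^2$.

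For small $\epsilon>0$, define $0<b_0<b_1$ by $\int_{b_0}^\infty\ce^{-U}=2\epsilon$ and $\int_{b_1}^\infty\ce^{-U}=\epsilon$. Then $b_1-b_0\geq\epsilon$, and convexity gives $U'(b_1)\leq1/\epsilon$. Order the vertices so that $V_0$ comes first. Let $\eta^s_w$ be the value of $\eta$ at the first vertex of the component of $w$ in the subgraph $\{e:|\nabla_e\phi|\geq s\}$, and put
\[
 X(\phi)=\frac1{b_1-b_0}\int_{b_0}^{b_1}\eta^s\,ds\in\cX .
\]
This vector field is bounded and Lipschitz, and $\nabla_eX=0$ when $|\nabla_e\phi|\geq b_1$. Let $Y=\sum_{w\notin V_0}(X_w\partial_wH-\partial_wX_w)$, which is bounded. Integration by parts, after mollifying $X$, gives $\E Y=0$, $\E[fY]=\E\langle\eta,X\rangle$ and
\begin{equation}\label{eq:Y}
 \E Y^2=\E\Big[\sum_{w,z}\partial_zX_w\,\partial_wX_z+\sum_eU''(\nabla_e\phi)(\nabla_eX)^2\Big].
\end{equation}

Call $e$ \emph{open} if $|\nabla_e\phi|\geq b_0$. For a nonempty connected set $A$ of edges, let $q(A)=\sum_{e\in A}(\nabla_e\eta)^2$. Such a set covers at most $2|A|$ vertices, and on them $\eta$ varies by at most $\sqrt{|A|q(A)}$. By Lemma~\ref{lem:indep}, $A$ is open with probability at most $(4C_0\epsilon)^{|A|/m}$. A given edge lies in at most $(2\ce\Delta)^k$ connected sets of size $k$. Hence
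\begin{equation}\label{eq:theta}
 \sum_A|A|^3q(A)(4C_0\epsilon)^{|A|/m}\leq\theta|\eta|^2,\qquad\text{where $\theta=\theta(\epsilon,\Delta)\to0$ as $\epsilon\to0$.}
\end{equation}

Outside the open clusters, $X_w=\eta_w$. The derivative $\partial_zX_w$ vanishes unless $z$ and $w$ lie in one open cluster $A$, and in that case $|\partial_zX_w|\leq\Delta\epsilon^{-1}\sqrt{|A|q(A)}$. Using $|\xi|^2\leq2\Delta\|\xi\|_2^2$ and~\eqref{eq:theta}, we obtain
\[
 \E|X-\eta|^2\leq4\Delta\theta|\eta|^2,\qquad \E\sum_{w,z}(\partial_zX_w)^2\leq4\Delta^2\epsilon^{-2}\theta|\eta|^2 .
\]

It remains to bound the last term of~\eqref{eq:Y}. We have $(\nabla_eX)^2\leq|A|q(A)$, where $A$ is the cluster of $e$ after $e$ is declared open. For fixed $A\ni e$, apply Lemma~\ref{lem:indep} to a scattered subset of $A$ of size at least $|A|/m$ that contains $e$. This gives
\[
 \E\big[U''(\nabla_e\phi)\,;\ |\nabla_e\phi|\leq b_1,\ A\setminus\{e\}\text{ open}\big]\leq\frac{2C_0}\epsilon(4C_0\epsilon)^{|A|/m-1}.
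\]
Summing over $A$ and $e\in A$ shows that the last term of~\eqref{eq:Y} is at most $\epsilon^{-2}\theta|\eta|^2$.

Fix $\epsilon$ so that $4\Delta\theta\leq1/4$. Then $\E[fY]\geq|\eta|^2/2$ and $\E Y^2\leq C|\eta|^2$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:kls}]
Insert $L^{-1}\preceq\Sigma/c$ into~\eqref{eq:lsi} and use Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:dyn}]
Let $\Lambda=C(\Delta)\Lambda(U)$. Since $L^{-1}\preceq\lambda^{-1}\mathrm{Id}$, Theorem~\ref{thm:main} gives
\[
 \Ent_\mu(f^2)\leq(\Lambda/\lambda)\,\E_\mu\|\partial f\|_2^2 .
\]
By Lemma~\ref{lem:herbst}, entropy decays at rate $4\lambda/\Lambda$ and the spectral gap is at least $2\lambda/\Lambda$. For the upper bound on the gap, test with $f=\sum_wy_w\phi_w$, where $y$ is a unit eigenvector of $L$ for $\lambda$. Proposition~\ref{pro:lower} gives $\Var f\geq c/\lambda$.

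For the second part, Lemma~\ref{lem:reg} gives
\[
 \KL(\nu_1|\mu)\leq\tfrac12\E_\mu\|\phi-\phi_0\|_2^2\leq\|\phi_0\|_2^2+\operatorname{tr}\Sigma .
\]
The Poincar\'e inequality implied by~\eqref{eq:lsi} gives $\operatorname{tr}\Sigma\leq\Lambda\operatorname{tr}L^{-1}\leq\Lambda n^2$. Now apply the first part from time $1$, followed by Pinsker's inequality. The additional unit of time is absorbed in the constant because $\lambda\leq2\Delta$.
\end{proof}

\section{Remarks and open questions}

\subsection*{Concentration}
By Lemma~\ref{lem:herbst}, every observable with $|Df|\leq r$ satisfies
\[
 \mu(|f-\E_\mu f|\geq t)\leq2\exp\Big(-\frac{t^2}{C(\Delta)\Lambda(U)\,r^2}\Big).
\]
This applies with $r=1$ to any $1$-Lipschitz function of the vector of increments. It also applies to a single height and to the maximum height, with $r^2$ the largest effective resistance from a vertex to $V_0$.

\subsection*{The role of the degree}
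The constant must depend on $\Delta$. Take the hammock on the complete graph with one pinned vertex. Given the other heights, $\phi_u$ is uniform on an interval of length at least $1$, while $(L^{-1})_{uu}=2/n$. So $\Lambda(G,U)\geq n/12$. The value of $C(\Delta)$ given by our proof is very large, and we have not tried to improve it.

\subsection*{External fields}
Unlike the Bakry--\'Emery bound, Theorem~\ref{thm:main} does not survive linear tilts of $\mu$. Take the hammock on a ladder with $k$ rungs and one pinned corner, and tilt strongly toward increment $1$ along both rails. In the limit, all rungs carry the same uniform increment. The function $k^{-1/2}\sum_{\rm rungs}\nabla_e\phi$ then has $|Df|\leq1$ and variance $k/3$. So no argument that is uniform over tilts can prove the theorem.

\subsection*{Open questions}
\begin{enumerate}
\item For subquadratic potentials such as $|x|$, inequality~\eqref{eq:lsi} fails, and our proof does not give its Poincar\'e form. Can the argument be run with a modified log-Sobolev inequality instead?
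\item Is $C(\Delta)$ polynomial in $\Delta$?
\item Does Theorem~\ref{thm:main} extend to slightly non-convex potentials, such as $x^4-\epsilon x^2$ for small $\epsilon$?
\end{enumerate}

\appendix
\section{Standard technical results}

The statements below hold in any finite-dimensional Euclidean space, with gradient $D$ and norm $|\cdot|$.

\begin{lem}[Entropy inequality]\label{lem:entropy}
For probability measures $\nu$ and $\pi$, a bounded function $f$ and an event $\cA$,
\[
 \E_\nu f\leq\KL(\nu|\pi)+\log\E_\pi\ce^f,\qquad \nu(\cA)\log\big(1/\pi(\cA)\big)\leq\KL(\nu|\pi)+\log2 .
\]
\end{lem}

\begin{lem}[{\cite{KLS95,Bob99}}]\label{lem:cheeger}
There is an absolute constant $C$ such that, for every log-concave probability measure $\pi$, every point $x_0$ and every Lipschitz function $h$,
\[
 \E_\pi|h-\E_\pi h|\leq C\big(\E_\pi|x-x_0|^2\big)^{1/2}\,\E_\pi|Dh| .
\]
\end{lem}

\begin{lem}[{\cite[Chapter~5]{BGL14}}]\label{lem:herbst}
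Suppose that $\Ent_\pi(f^2)\leq\Lambda\E_\pi|Df|^2$ for all $f$. Then $\Var_\pi f\leq\frac\Lambda2\E_\pi|Df|^2$, and every $1$-Lipschitz $f$ satisfies $\pi(f-\E_\pi f\geq t)\leq\ce^{-t^2/\Lambda}$. Along the diffusion with Dirichlet form $\E_\pi|Df|^2$, relative entropy decays at least as fast as $\ce^{-4t/\Lambda}$.
\end{lem}

\begin{lem}[{\cite{ASZ09}}]\label{lem:reg}
Let $\pi$ be log-concave, and let $\nu_t$ be the law of the diffusion with Dirichlet form $\E_\pi|Df|^2$, started at a point $x_0$ in the support of $\pi$. Then $\KL(\nu_t|\pi)\leq\E_\pi|x-x_0|^2/(2t)$.
\end{lem}

In the remaining lemmas, $\Omega$ is a closed ball and $H$ is smooth and convex on $\Omega$. The probability measure $\pi$ has density proportional to $\ce^{-H}$ on $\Omega$, and $\cL f=\operatorname{tr}D^2f-\langle DH,Df\rangle$. The optimal log-Sobolev constant $\Lambda$ of $\pi$ is finite and positive.

\begin{lem}[{Reilly's formula, see~\cite{KM17}}]\label{lem:reilly}
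If $g$ is smooth on $\Omega$ and has zero normal derivative, then
\[
 \E_\pi\big[\|D^2g\|_{\rm HS}^2+\langle D^2H\,Dg,Dg\rangle\big]\leq\E_\pi(\cL g)^2 .
\]
\end{lem}

\begin{lem}[{\cite{McC97,OV00,BGL01}}]\label{lem:transport}
Let $\KL(\nu|\pi)<\infty$, and let $T$ be the optimal map from $\nu$ to $\pi$ for the quadratic cost. Then $\E_\nu|x-Tx|^2\leq\Lambda\KL(\nu|\pi)$. If $\nu_s$ is the image of $\nu$ under $(1-s)\mathrm{id}+sT$, then $s\mapsto\KL(\nu_s|\pi)$ is convex on $[0,1]$.
\end{lem}

\begin{lem}[{after~\cite{Rot81}}]\label{lem:min}
Let $\beta>1/\Lambda$. On $\{g\in H^1(\Omega):\E_\pi g^2=1\}$, the functional $\E_\pi|Dg|^2-\beta\Ent_\pi(g^2)$ attains a minimum $\kappa<0$. There is a minimizer that is smooth and strictly positive on $\Omega$, has zero normal derivative, and solves $-\cL g=g(\beta\log g^2+\kappa)$.
\end{lem}
\begin{proof}
The infimum is negative because $\beta>1/\Lambda$. The space $H^1(\Omega)$ embeds compactly in $L^p$ for some $p>2$. By Jensen's inequality,
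\[
 \Ent_\pi(g^2)\leq\tfrac2{p-2}\log\E_\pi|g|^p\leq C_{\Omega,H}\log\big(2+\E_\pi|Dg|^2\big).
\]
Minimizing sequences are therefore bounded in $H^1$, and by compactness there is a minimizer, which we may take nonnegative. The stated equation, with Neumann boundary conditions, is its Euler--Lagrange equation. The multiplier is identified as $\kappa$ by testing against $g$. The right side grows more slowly than any power $g^{1+\epsilon}$, so elliptic $L^p$ estimates give $g\in C^1(\Omega)$.

For positivity, fix $x\in\Omega$ and let $y(t)=P_tg(x)$, where $P_t$ is the Neumann semigroup of $\cL$. Then $y(t)>0$ for $t>0$. Jensen's inequality for $g\log g$ gives $y'\leq-y(2\beta\log y+\kappa)$. So $\ce^{2\beta t}(\log y+\kappa/(2\beta))$ is non-increasing, and $g(x)=\lim_{t\downarrow0}y(t)>0$. Schauder estimates now show that $g$ is smooth up to the boundary.
\end{proof}

\end{document}
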